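\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\new\theorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

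\begin{document}
\title[Soliton resolution for generalized ZK equation]
{On soliton resolution for three-dimensional Zakharov--Kuznetsov equation with low power nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large solutions of $\partial_tu+\partial_1(\Delta u+|u|^p)=0$ in $H^1(\R^3)$. For $1<p\le 5/4$, we prove that in every region $x_1>bt$, $b>0$, a solution converges to a sum of decoupled solitons with fixed speeds, along a set of times of density one. The convergence holds for all times if the speeds are distinct. No smallness, symmetry or decay of the data is assumed. For $5/4<p\le2$, the same conclusion is reduced to one explicit interpolation inequality.
\end{abstract}
\maketitle

\section{Introduction}
This article is concerned with the generalized Zakharov--Kuznetsov equation
\begin{equation}\tag{ZK}\label{ZK}
\partial_tu+\partial_1(\Delta u+f(u))=0,\qquad u(0)=u_0\in H^1(\R^3),
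\end{equation}
where $u$ is real-valued, $x=(x_1,x_\perp)\in\R\times\R^2$, $f(u)=|u|^p$ and $1<p\le2$. The case $p=2$ is the classical equation. If $p$ is a fraction with even numerator and odd denominator, such as $6/5$, then $f(u)=u^p$. We set $F(u)=|u|^pu/(p+1)$. The mass and the energy are
\[
M[u]=\int u^2\,dx,\qquad E[u]=\int e\,dx,\qquad e=|\nabla u|^2-2F(u).
\]
Let $Q$ be the positive radial $H^1$-solution of $\Delta Q-Q+Q^p=0$, and let $Q_c=c^{1/(p-1)}Q(\sqrt c\,\cdot)$. Then $Q_c(x-cte_1)$ solves \eqref{ZK} for every $c>0$ and is called a soliton. By scaling and the relation $\frac{d}{dc}E[Q_c]=-c\frac d{dc}M[Q_c]$,
\begin{equation}\label{kappa}
E[Q_c]=-\kappa cM[Q_c],\qquad \kappa:=\frac{7-3p}{5-p}\in(0,1).
\end{equation}

Solitons move to the right and linear waves move to the left. The soliton resolution conjecture therefore predicts that only solitons remain in a region $x_1>bt$, $b>0$. For the KdV equation, this was shown for decaying data by inverse scattering \cite{ES}. For non-integrable equations, results for data of any size come mainly from wave equations, see \cite{DKM}. For the generalized KdV equations, Martel and Merle \cite{MM} proved asymptotic stability of solitons by means of a Liouville theorem near the soliton. The mass-critical case was recently treated up to, and slightly above, the ground state mass \cite{ZLL,Crit}.

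For Zakharov--Kuznetsov equations, orbital stability is due to de Bouard \cite{dB}. C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} proved a Liouville theorem near the soliton and asymptotic stability in two dimensions. The three-dimensional quadratic case was settled by Farah, Holmer, Roudenko and Yang \cite{FHRY}, and sums of solitons are treated in \cite{CMPS,PV}. In all these results the data are close to solitons. For large data, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP} obtained decay in certain regions which contain no solitons. We know of no published description of the region $x_1>bt$ for arbitrary data. Our aim is to give one.

\subsection*{Main results}
Since $f$ is not smooth, we work with weak solutions which have Kato's local smoothing property \cite{Ka}.

\begin{definition}
A distributional solution $u\in L^\infty((0,\infty),H^1)\cap C([0,\infty),L^2)$ of \eqref{ZK} is \emph{admissible} if, for each $T>0$, the quantity $\int_0^T\int_{|x_1-R|<1}|\nabla^2u|^2\,dx\,dt$ is finite for all $R\in\R$ and tends to zero as $R\to+\infty$.
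\end{definition}

Every $u_0\in H^1$ gives an admissible solution (Proposition \ref{exist}). We neither claim nor use uniqueness. The main result is the following.

\begin{theorem}\label{main1}
Suppose $1<p\le5/4$. Let $u$ be an admissible solution. Then there exist an empty, finite or infinite sequence $c_1\ge c_2\ge\dots>0$ with $\sum_jM[Q_{c_j}]\le M[u_0]$, points $z_j(t)\in\R^3$, and a set $\mathcal T\subset(0,\infty)$ with $|\mathcal T\cap(0,T)|/T\to1$, with the following properties.
\begin{enumerate}
\item For every $\beta\in C_c((0,\infty))$,
\[
\lim_{t\to\infty}\int\beta(x_1/t)u(t)^2dx=\sum_j\beta(c_j)M[Q_{c_j}].
\]
\item As $t\to\infty$ in $\mathcal T$, we have $e_1\cdot z_j(t)/t\to c_j$, $|z_i(t)-z_j(t)|\to\infty$ for $i\ne j$, and
\begin{equation}\label{resol}
\Bigl\|u(t)-\sum_{c_j>b}Q_{c_j}(\cdot-z_j(t))\Bigr\|_{H^1(x_1>bt)}\to0
\end{equation}
for every $b>0$ different from all $c_j$.
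\item If the speeds $c_j>b$ are distinct, then \eqref{resol} holds without the restriction $t\in\mathcal T$.
\end{enumerate}
\end{theorem}

The condition $p\le5/4$ enters only through our second result, which says that energy always flows to the left.

\begin{theorem}\label{main2}
Suppose $1<p\le 5/4$. Then, for all nonzero $u\in H^2(\R^3)$,
\begin{equation}\label{K}
K[u]:=\int(\Delta u+f(u))(\Delta u+f(u)+2\partial_1^2u)\,dx>0.
\end{equation}
\end{theorem}

\begin{remark}
We prove Theorem \ref{main1} for every $p\in(1,2]$ for which \eqref{K} holds. We do not know whether \eqref{K} holds for $p=2$, so the classical equation is only reduced to this inequality. We also do not know whether $\mathcal T$ can be removed when some speeds coincide.
\end{remark}

The proof of Theorem \ref{main1} combines concentration-compactness and rigidity. Time averages of a solution split into a vanishing part and an invariant measure on profiles modulo translations; compare the compactification in \cite{MV}. Almost every profile has a mean velocity. If this velocity points to the right, then the profile is a soliton, whatever its size (Theorem \ref{rigid}, which holds for all $1<p\le2$). Otherwise its mean energy is positive by \eqref{K}. As a consequence, a combination of mass and energy is asymptotically monotone, and a minimization over all its limits shows that it converges. Comparing the fluxes of mass and energy is an idea of Tao \cite{Ta} for the defocusing gKdV equation.

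The rigidity theorem rests on analytic continuation along complex characteristic varieties. For linear equations, this idea is used in theorems of Rellich type \cite{Ho,KV}. Complex analysis on the Fourier side was applied to unique continuation for nonlinear dispersive equations in \cite{Bo}.

Section 2 collects local conservation laws. Theorem \ref{main2} is proven in Section 3 and the rigidity theorem in Section 4. We study time averages in Section 5 and prove Theorem \ref{main1} in Section 6.

\section{Local conservation laws}
Throughout, $B$ is a bound on the $H^1$-norm of the solutions considered, and constants may depend on $B$ and $p$. We write $B_r$ for the ball of radius $r$ about the origin. With $v=\Delta u+f(u)$, set
\[
\mathbf j=(2pF(u)-|\nabla u|^2)e_1-2\partial_1u\nabla u,\qquad
\mathbf q=-v^2e_1-2v\nabla\partial_1u .
\]
Let $j$ and $q$ be their first components. Note that $\int q\,dx=-K[u]$. On any unit cube $\square$, the H\"older and Sobolev inequalities give
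\begin{equation}\label{cube}
\int_\square(|u|^{p+1}+|u|^{2p})\le C\norm{u}_{L^3(\square)}^{p-1}\norm{u}_{H^1(\square)}^2 .
\end{equation}
The coefficient is small if the mass in $\square$ is small. The left side is also at most $\int_\square(\eps|\nabla u|^2+C_\eps u^2)$ for any $\eps>0$. For a weight $\omega(x_1)\ge0$, we have $\int\omega\,\partial_1^2u\,\partial_k^2u=\int\omega(\partial_1\partial_ku)^2-\frac12\omega''(\partial_ku)^2$ for $k=2,3$. Hence
\begin{equation}\label{qbound}
\int\omega q\le-\frac12\int\omega|\nabla^2u|^2+C\int(\omega f(u)^2+|\omega''||\nabla u|^2).
\end{equation}

\begin{lemma}
Every distributional solution in $L^\infty_tH^1$ satisfies
\begin{equation}\label{mass}
\partial_tu^2+\dv\mathbf j+\partial_1\Delta u^2=0,
\end{equation}
conserves mass, and is continuous in $L^2$. If moreover $\nabla^2u\in L^2_{\mathrm{loc}}$ in space-time, then
\begin{equation}\label{energy}
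\partial_te+\dv\mathbf q+2\partial_1\dv(v\nabla u)=0,
\end{equation}
and this identity may be integrated between any two times.
\end{lemma}
\begin{proof}
Let $u^\eps$ be a mollification in $x$, and compute the time derivatives of its densities. For \eqref{mass}, we pass to the limit using $\nabla f(u)\in L^{3/2}_{\mathrm{loc}}$. Conservation of mass follows by a cutoff, and together with weak continuity it gives strong continuity. For \eqref{energy}, the additional term is $2(f(u^\eps)-f(u)^\eps)\partial_1v^\eps$. Its first factor tends to zero in $L^2_tH^1_{\mathrm{loc}}$, so it disappears after an integration by parts.
\end{proof}

For an admissible solution, \eqref{energy} may be tested against smooth $\chi(t,x_1)$ which vanish for $x_1\ll0$ and are constant for $x_1\gg0$.

\begin{proposition}\label{exist}
For any $u_0\in H^1$ there exists an admissible solution.
\end{proposition}
\begin{proof}
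Let $S$ be convolution with a standard radial mollifier at scale $\eps$. Replace $f(u)$ by $Sf(Su)$ and $u_0$ by $Su_0$. The new nonlinearity is locally Lipschitz from $L^2$ to every $H^k$, and $M$ and $\int|\nabla u|^2-2F(Su)$ are conserved. So there is a global smooth solution, bounded in $H^1$ uniformly in $\eps$ because $p<7/3$.

Let $\chi=(1+\exp(R-x_1))^{-1}$ and $Y=\int\chi(|\nabla u|^2-2F(Su)+Au^2)$. For large $A$, $Y$ is comparable to $\int\chi(|\nabla u|^2+u^2)$. The computation behind \eqref{energy} produces one new term, of size $|\int v\,\partial_1[S,\chi]f(Su)|$. The kernel of $\partial_1[S,\chi]$ is bounded by $\chi'$ times a convolution kernel of uniformly bounded $L^1$-norm. Thus \eqref{cube} and \eqref{qbound} give
\[
Y'+\tfrac14\int\chi'|\nabla^2u|^2\le CY
\]
uniformly in $\eps$ and $R$. Since $Y(0)\to0$ as $R\to+\infty$, uniformly in $\eps$, any weak limit as $\eps\to0$ is admissible.
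\end{proof}

Let $u$ be admissible. We write $\sigma=x_1/t$ and
\[
g_c=q+\kappa cj-c(e+\kappa cu^2).
\]
This is the flux of $e+\kappa cu^2$ through a plane moving with speed $c$. For $\rho,\beta\in C_c^\infty((0,\infty))$, define
\[
\cJ_\rho(t)=\int\rho(c)\int_{x_1>ct}(e+\kappa cu^2)\,dx\,dc,\qquad
\cN_\beta(t)=\int\beta(\sigma)u^2dx .
\]
An integration by parts in $c$ shows
\begin{equation}\label{second}
\cJ_{\beta''}=\int\beta'(\sigma)(e+\kappa\sigma u^2)dx-\kappa\cN_\beta .
\end{equation}
Test \eqref{energy} against $\chi(x_1/t_0)$, where $\chi'$ is the square of a cutoff function. By \eqref{qbound}, we obtain
\begin{equation}\label{hess}
\int_{t_0}^{2t_0}\int_{|x_1|\le At_0}|\nabla^2u|^2dx\,dt\le C_At_0\qquad(t_0\ge1).
\end{equation}
This controls the contribution of the last term of \eqref{energy}. Therefore, for $1\le t_0\le t_1$,
\begin{align}
\cJ_\rho(t_1)-\cJ_\rho(t_0)&=\int_{t_0}^{t_1}\!\!\int\rho(\sigma)g_\sigma\,dx\frac{dt}t+O(t_0^{-1}),\label{dJ}\\
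\cN_\beta(t_1)-\cN_\beta(t_0)&=\int_{t_0}^{t_1}\!\!\int\beta'(\sigma)(j-\sigma u^2)\,dx\frac{dt}t+O(t_0^{-1}).\label{dN}
\end{align}
The second identity also holds if $\beta$ is constant for large $\sigma$. If $\rho\ge0$, then $\int\rho(\sigma)g_\sigma dx$ is bounded above by \eqref{qbound}.

\begin{lemma}\label{small}
\begin{enumerate}
\item For each $b>0$ there is $m_0>0$ with the following property. Let $I\subset(b,\infty)$ be open and $0\le\rho\in C_c^\infty(I)$. If $t_0$ is large and $\int_{\sigma\in I}u^2\le m_0$ on $[t_0,t_1]$, then $\cJ_\rho(t_1)\le\cJ_\rho(t_0)+C_\rho/t_0$, and $\int\rho(\sigma)(j-\frac\sigma2u^2)dx\le C_\rho/t$ on $[t_0,t_1]$.
\item There is $c_*$ such that $\norm{u(t)}_{H^1(x_1>c_*t)}\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{qbound},
\[
\int\rho g_\sigma\le\int\rho\bigl(C|u|^{2p}+C\sigma|u|^{p+1}-\sigma|\nabla u|^2-\kappa\sigma^2u^2\bigr)+O(t^{-2}),
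\]
and $j\le C|u|^{p+1}-|\nabla u|^2$. The weights vary by $O(1/t)$ on a unit cube, so (1) follows from \eqref{cube}.

If $\supp\rho$ lies far enough to the right, the same estimates hold without smallness. Apply them to $u(t-T)$ with $t_0=T$. The initial values of $\cJ_\rho$, and of $\cN_\beta$ with $\beta'=\rho$, tend to zero as $T\to\infty$. For fixed $T$, the time shift changes these functionals by $o(1)$ as $t\to\infty$. Hence $\cN_\beta\to0$ and $\limsup\cJ_\rho\le0$ for all such $\rho$. The first fact removes the potential energy, and the second then gives (2).
\end{proof}

\section{Proof of Theorem \ref{main2}}
We add a divergence to the integrand and minimize over the Hessian. Where $u$ is large and positive, our vector field resembles those used for the Lane--Emden equation \cite{GS}. It has to be changed elsewhere because $u$ has no sign.

With $a=k_1^2$ and $b=|k_\perp|^2$, the quadratic part of $K$ has symbol $(a+b)(3a+b)\ge(\sqrt3a+b)^2$. Hence, after a dilation in $x_1$, $K$ is bounded below by a positive multiple of
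\[
K_1=\int(\Delta u)^2+f(u)^2-2f'(u)\bigl(|\nabla u|^2+\epsilon(\partial_1u)^2\bigr),\qquad\epsilon=\tfrac2{\sqrt3}-1 .
\]
If $u\le0$, then $K_1\ge\int f(u)^2$. So it suffices to show $K_1\ge\frac1{750}\int u_+^{2p}$, and we may assume $u\in C_c^\infty$.

Let $N^\circ$ denote the trace-free part of a matrix $N$. Then $\int(\Delta u)^2=\int\frac56(\Delta u)^2+\frac14|(\nabla^2u)^\circ|^2$. For $\xi\in\R^3$, put $r=|\xi|$, $\vartheta=2/(p+1)\in[8/9,1)$, and
\begin{gather*}
\Psi(u,\xi)=u_+^p\bigl(\tfrac95I+\tfrac15(e_1\otimes e_1)^\circ\bigr)\xi-\phi\,\xi,\\
\phi=\frac{2r^2}{7u+2r^\vartheta}\quad(u\ge0),\qquad
\phi=r^{2-\vartheta}+\tfrac32|u|r^{2-2\vartheta}\quad(u\le0).
\end{gather*}
The field $\Psi$ is locally Lipschitz, and $N=\partial_\xi\Psi$ is symmetric. Add $\dv\Psi(u,\nabla u)$ to the integrand and complete the squares in $\nabla^2u$. We obtain $K_1\ge\int\mathcal B(u,\nabla u)$, where
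\[
\mathcal B=f^2-2f'(r^2+\epsilon\xi_1^2)+\xi\cdot\partial_u\Psi-\tfrac1{30}(\tr N)^2-|N^\circ|^2 .
\]
We claim $\mathcal B\ge u_+^{2p}/750$. By homogeneity we may take $r=1$.

\emph{The case $u>0$.} Put $y=2/(7u+2)\in(0,1)$ and $m=\xi_1^2-\frac13\in[-\frac13,\frac23]$. Then $\phi=y$, $\partial_r\phi=y(2-\vartheta y)$, $\partial_u\phi=-\frac72y^2$ and $uy=\frac27(1-y)$. Expanding, we find
\begin{gather*}
\mathcal B=\tfrac1{750}u^{2p}-u^{p-1}L+\vartheta y^3(3-\tfrac7{10}\vartheta y),\\
L=p\bigl(\tfrac{1-m}5+2\epsilon(m+\tfrac13)\bigr)-\tfrac27(1-y)\bigl(\tfrac9{25}(5-\vartheta y)+\tfrac{2m}5(2-\vartheta y)\bigr).
\end{gather*}
The last term of $\mathcal B$ is at least $2.1y^3$. The quantity $L$ is affine in $m$, and it increases if we replace $p$ by $5/4$ and $\vartheta$ by $1$. Evaluating at $m=\frac23$ and $m=-\frac13$ gives $L\le\max(L_1,L_2)$, where
\[
L_1=-0.196+0.846y-0.179y^2,\qquad L_2=-0.104+0.503y .
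\]
The tangent lines to $2.1y^3$ at $y=1/3$ and $y=2/7$ show
\[
2.1y^3\ge0.7y-0.156\ge L_1,\qquad 2.1y^3\ge0.514y-0.098\ge L_2,
\]
where we used $0.146^2<4\cdot0.04\cdot0.179$. This proves the claim for $u\le1$, that is, for $y\ge2/9$. If $y\le1/5$, then $L<0$. If $1/5\le y\le2/9$, then $u\le8/7$ and $L\le0.008$, so that $u^{p-1}L<0.01<2.1y^3$.

\emph{The case $u=-s<0$.} Put $\tau=(p-1)/2\in(0,\frac18]$, so that $1-\vartheta\le\tau$. We have $s^{p-1}\ge\min(s,1)$ and $s^{2p-1}\ge1+4\tau(s-1)$. Hence
\begin{align*}
\mathcal B\ge{}&\tfrac32+(1+4\tau)s^2-4\tau s+(2+4\tau)\min(s,1)\\
&-\tfrac1{30}\bigl(4+\tau+(\tfrac92+3\tau)s\bigr)^2-\tfrac23(1+\tau+3\tau s)^2 .
\end{align*}
The right side is concave in $\tau$. At $\tau=0$ and $\tau=\frac18$, it is at least
\[
0.3-1.2s+0.325s^2+2\min(s,1),\qquad 0.089-2.404s+0.614s^2+2.5\min(s,1),
\]
respectively. Both have positive coefficients for $s\le1$ and negative discriminant for $s\ge1$. This completes the proof.\qed

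\section{Rigidity of recurrent solutions}
Let $\cX$ be the set of functions $U:\R\to H^1$ which are bounded by $B$ and are $B'$-Lipschitz into $H^{-2}$. Here $B'$ is so large that all solutions bounded by $B$ have this property. With the topology of $C_{\mathrm{loc}}(\R,L^2_{\mathrm{loc}})$, the space $\cX$ is compact and metrizable, and the solutions form a closed subset.

For a nonzero solution $U\in\cX$, let $z_U(t)\in\R^3$ consist of the smallest medians of the three marginals of $U(t)^2$. Let $\cY$ be the set of nonzero solutions with $z_U(0)=0$. It carries the Borel flow $\Theta_tU=U(t+\cdot,z_U(t)+\cdot)$. In this section, $\PP$ is a $\Theta$-invariant measure on $\cY$ such that
\begin{equation}\label{integrable}
\int_\cY\int_0^1\norm{U(t)}_{H^2}^2dt\,d\PP<\infty .
\end{equation}
The measure $M[U]\,d\PP$ is finite and invariant. By Birkhoff's theorem, each density $a$ among $e,\mathbf j,\mathbf q$ has almost surely an average $\bar a=\lim_{T\to\pm\infty}T^{-1}\int_0^T\int a\,dx\,dt$. We define the mean velocity by $V=\bar{\mathbf j}/M[U]$.

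\begin{lemma}\label{velocity}
For almost every $U$, we have $\bar{\mathbf q}=\bar eV$ and
\begin{equation}\label{sublinear}
\lim_{|t|\to\infty}\int_{|x-Vt|>\eps|t|}U(t)^2dx=0\quad\text{for all }\eps>0 .
\end{equation}
\end{lemma}
\begin{proof}
Birkhoff's theorem also gives, for $a=U^2,e,\mathbf j,\mathbf q$,
\begin{equation}\label{tight}
\lim_{R\to\infty}\lim_{T\to\pm\infty}\frac1T\int_0^T\int_{|x-z_U(t)|>R}|a|\,dx\,dt=0 .
\end{equation}
By \eqref{mass}, the measures $T^3U(Ts,Tx)^2dx$ are tight and equicontinuous in $s$ as $T\to\infty$. By \eqref{tight}, any limit is a point mass for almost every $s$. So it equals $M\delta_{\Xi(s)}$ for all $s$, where $\Xi$ is continuous and $\Xi(0)=0$. It follows that $z_U(Ts)/T\to\Xi(s)$ locally uniformly along the subsequence, and that $T^3a(Ts,Tx)\to\bar a\,\delta_{\Xi(s)}ds$. The limits of \eqref{mass} and \eqref{energy} now read $M\Xi'=\bar{\mathbf j}$ and $\bar e\,\Xi'=\bar{\mathbf q}$.
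\end{proof}

\begin{theorem}[rigidity]\label{rigid}
Suppose $1<p\le2$. Almost every $U$ with $V_1>0$ is the soliton $Q_c(x-cte_1)$ with $c=V_1$.
\end{theorem}

The rest of this section proves this theorem. Fix $U$ satisfying \eqref{sublinear} with $V_1>0$. We say that a function of $t$ is \emph{tempered} if it is $O(e^{\eps|t|})$ for every $\eps>0$. We begin with exponential decay, which is obtained by the monotonicity method of \cite{LM,CMPS}.

\begin{lemma}\label{decay}
There is $\delta=\delta(B,V)>0$ such that $e^{\delta|x-Vt|}U(t)$ is tempered in $L^2\cap L^\infty$. Moreover, $\int U\,dx\ne0$ and $V_\perp=0$.
\end{lemma}
\begin{proof}
Let $n$ be a unit vector close to $e_1$, and let $\gamma=n\cdot V/2>0$. Test \eqref{mass} on $t\le t_0$ against
\[
\chi\bigl(\delta(n\cdot(x-Vt_0)-R+\gamma(t_0-t))\bigr),\qquad\chi(s)=(1+e^{-s})^{-1}.
\]
For small $\delta$, the derivative of the weighted mass is at most
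\[
\delta\int\chi'\,\bigl(-\tfrac12|\nabla U|^2-\tfrac\gamma2U^2+C|U|^{p+1}\bigr).
\]
By \eqref{cube} and \eqref{sublinear}, only cubes in $|x-Vt|\le\eps|t|+C_\eps$ contribute positively. On these cubes $\chi'\le C_\eps e^{\delta(\eps|t|-R-\gamma(t_0-t))}$. The weighted mass tends to zero as $t\to-\infty$, and so it is at most $C_\eps e^{\delta\eps|t_0|-\delta R}$ at $t_0$. Letting $R\to\infty$, we see that $\int e^{\delta n\cdot(x-Vt)}U^2$ is tempered. The symmetry $(t,x)\mapsto(-t,-x)$ gives the same for $-n$. This yields the $L^2$-bound, with a smaller $\delta$.

Put $u=U(t,x+Vt)$. For $\theta$ with direction close to $e_1$, the linear flow conjugated by $e^{\theta\cdot x}$ has symbol bounded by $Ce^{-ct|k|^2}$ for $0\le t\le1$. Hence
\[
\|e^{\theta\cdot x}u(t)\|_{H^{s+7/8}}\le C\|e^{\theta\cdot x}u(t-1)\|_{L^2}+C\sup_{[t-1,t]}\|e^{\theta\cdot x}f(u)\|_{H^s},
\]
and similarly for $-\theta$ backward in time. Suppose $e^{\delta|x|}u$ is tempered in $L^r$. Then, for small $\theta$, H\"older's inequality shows that $e^{\theta\cdot x}f(u)$ is tempered in $W^{1,2r/(r+2)}\subset H^{1-3/r}$. We may start with $r=5$ by interpolation. Decreasing $\delta$ at each step, we reach $r=12$ and then $r=\infty$.

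Finally, let $\ell(\theta)=\int e^{\theta\cdot x}U(0)dx$. For small $\theta$ with $\theta\cdot V>\theta_1|\theta|^2$, the equation gives
\[
\ell(\theta)=\theta_1\int_{-\infty}^0e^{-\theta_1|\theta|^2t}\int e^{\theta\cdot x}|U|^p\,dx\,dt .
\]
By interpolation between $L^p$ and $L^6$, $\int|U|^p$ is bounded below. So Fatou's lemma shows $\ell(re_1)/r\to\infty$ as $r\downarrow0$, and therefore $\ell(0)\neq0$. If $V_\perp\ne0$, the formula gives $\ell(0,rV_\perp)=0$ for small $r>0$, which is a contradiction.
\end{proof}

By scaling we may suppose $V=e_1$. The integrals $\int U$ and $\int x_\perp U$ are conserved. We translate $U$ in $x_\perp$ so that the second one vanishes, and set $u=U(t,x+te_1)$. Then $(w,g)=(u,f(u))$ solves
\begin{equation}\label{lin}
\partial_tw+\partial_1(\Delta w-w+g)=0,\qquad |g|\le C_\eps e^{\eps|t|-2\delta|x|}|w|\quad\text{for all }\eps>0,
\end{equation}
with a new $\delta\in(0,1/10)$. So does the pair $w=u(\cdot+h)-u$, $g=f(u(\cdot+h))-f(u)$, for any time shift $h$.

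\subsection*{Analytic continuation}
Let $(w,g)$ be one of these pairs. Let $\cC(w)$ be the interior of the convex set of $\theta\in\R^3$ for which $\|e^{\theta\cdot x}w(t)\|_{L^2}$ is tempered. We may assume $B_{2\delta}\subset\cC(w)$. By \eqref{lin}, $\cC(w)+B_{2\delta}\subset\cC(g)$. For $\zeta=k+i\theta$, let $\hat w=\int e^{-i\zeta\cdot x}w\,dx$. Then
\begin{equation}\label{ode}
\partial_t\hat w=i\Omega\hat w-i\zeta_1\hat g,\qquad\Omega(\zeta)=\zeta_1(\zeta\cdot\zeta+1).
\end{equation}
For $\theta\in\cC(g)$ and $\pm\Im\Omega>0$, define
\begin{equation}\label{W}
W(t,\zeta)=-i\zeta_1\int_{\mp\infty}^te^{i(t-s)\Omega}\hat g(s,\zeta)ds .
\end{equation}
This is the only tempered solution of \eqref{ode}, so it agrees with $\hat w$ when $\theta\in\cC(w)$. We set $W=\hat w$ on all of $\R^3+i\cC(w)$.

Call $\zeta$ \emph{regular} if it has a neighborhood to which $W$ extends holomorphically as a map into $e^{\eps|t|}C_b(\R)$, for every $\eps>0$. Points of $\R^3+i\cC(g)$ with $\Omega\notin\R$ are regular. By a \emph{leaf} we mean a connected component of $\{\Omega=\omega,\ \nabla\Omega\ne0\}$ in $\R^3+i\cC(g)$, where $\omega\in\R$. The next lemma is a simple case of propagation of holomorphic extendability \cite{HT}.

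\begin{lemma}\label{leaf}
If a leaf contains a regular point, then all its points are regular.
\end{lemma}
\begin{proof}
Use local coordinates $(\Omega,z)\in D\times Z$, where $D$ is a disc and $Z$ is a ball. Suppose $(\omega,z_0)$ is regular. Expand $W=\sum a_n(z)(\Omega-\omega-ir)^n$ with small $r>0$. The functions $n^{-1}\log\|a_n\|$ are plurisubharmonic. Their upper limit is at most $-\log r$ locally uniformly, and is uniformly smaller near $z_0$. By the sub-mean value inequality on a chain of balls, it is uniformly smaller near each point of $Z$, with a gain independent of $\eps$. So $W$ extends from above across $\{\omega\}\times Z$. It also extends from below, and the two extensions agree since they agree near $(\omega,z_0)$.
\end{proof}

\begin{lemma}\label{high}
Let $\Lambda$ be large, $|\theta|\le\Lambda$ and $0<\gamma\le\Lambda$. Suppose $[0,\theta]+\overline{B_\delta}\subset\cC(g)$, where $[0,\theta]$ is a segment. Suppose also that $\|e^{\theta'\cdot x}g\|_{L^2}$ for $\theta'$ in this set, and $\|e^{\theta'\cdot x}w\|_{L^2}$ for $|\theta'|\le\delta$, are at most $Ge^{\gamma|t|}$. Then all points $k+i\theta$ with $|k|\ge\Lambda^4$ are regular, and
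\[
\norm{W(t,\cdot+i\theta)}_{L^2(|k|\ge\Lambda^4)}\le\Lambda^CGe^{\gamma|t|}.
\]
\end{lemma}
\begin{proof}
Put $b=\nabla\Omega(k)$, so that $b_1\ge|k|^2$. If $\Omega(k+i\theta)$ is real, then $\theta\cdot b=O(\Lambda^3)$. For $0\le\tau\le1$, the equation $\Omega(k+i\tau\theta+ze_1)=\Omega(k+i\theta)$ then has a unique small root $z=O(\Lambda^2/|k|)$. So the leaf reaches $\R^3+i\cC(w)$, and Lemma \ref{leaf} applies.

For $|\zeta-k|\le4\Lambda$, we have $\Im\Omega(\zeta)=b\cdot\Im\zeta+O(|k|^2\Lambda^{-2})$. Wherever $|\Im\Omega|\ge|k|^2/(5\Lambda)$, formula \eqref{W} gives
\begin{equation}\label{heat}
|W(t,\zeta)|\le C\Lambda\int|t-s|^{-1/2}e^{-2\Lambda|t-s|}|\hat g(s,\zeta)|ds .
\end{equation}
This applies at $k+i\theta$ if $|\theta\cdot b|\ge|k|^2/(4\Lambda)$. Otherwise we use the maximum principle along
\[
\zeta(z)=k+i(1-z^2)\theta+ze_1,\qquad|\Re z|\le1,\quad|\Im z|\le1/\Lambda .
\]
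Here $\Im\zeta(z)\in[0,\theta]+B_{\delta/2}$. On the horizontal sides \eqref{heat} applies. On the vertical sides $|\Im\zeta|<\delta/2$ and $W=\hat w$. By the mean value inequality and Plancherel's theorem, the suprema of $|\hat g(s)|$ and $|\hat w(s)|$ over the relevant $\zeta$ have $L^2(dk)$-norms at most $C\Lambda^{3/2}Ge^{\gamma|s|}$. Minkowski's inequality ends the proof.
\end{proof}

Combining this lemma, compactness for bounded $k$, and the Paley--Wiener theorem, we obtain the following criterion:
\begin{equation}\label{crit}
\begin{gathered}
\text{if $[0,\theta)\subset\cC(w)$ and all points of $\R^3+i\theta$ are regular,}\\
\text{then $\theta\in\cC(w)$.}
\end{gathered}
\end{equation}
We shall use the vectors $\bn=(\frac12,\frac{\sqrt3}2,0)$ and $\bn'=(\frac12,-\frac{\sqrt3}2,0)$. If $\zeta=\xi\bn+\eta\bn'+\zeta_3e_3$, then
\begin{equation}\label{oblique}
2\Omega=\xi^3+\eta^3+(1+\zeta_3^2)(\xi+\eta).
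\end{equation}
When $\eta,\zeta_3$ are real and $\xi=\alpha+i\Lambda$, this gives
\begin{equation}\label{imag}
2\Im\Omega=\Lambda(3\alpha^2+\zeta_3^2+1-\Lambda^2).
\end{equation}
Let $\cK$ be the convex hull of the eight images of $\bn$ under $x\mapsto-x$ and quarter turns about $e_1$. It contains $\overline{B_{1/2}}$. By the symmetries of the equation, an argument for $\bn$ applies to each vertex of $\cK$.

\begin{lemma}\label{entire}
For almost every $U$ with $V_1>0$ and for all $h$, the function $w=u(\cdot+h)-u$ satisfies $\cC(w)=\R^3$.
\end{lemma}
\begin{proof}
\emph{Step 1.} We first consider the pair $(u,f(u))$. Suppose $B_r\subset\cC(u)$ with $r\le1$. Let $|\theta|=r$ and $\Omega(k+i\theta)\in\R$. If $\nabla\Omega\notin\C\theta$, then $|\Im\zeta|^2$ has nonzero differential along the leaf. The leaf then enters $\R^3+iB_r$, so the point is regular. Now put $b=(|k|^2+1-r^2)e_1+2k_1k$. One computes
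\[
\Im\Omega=\theta\cdot b,\qquad\Re\nabla\Omega=b-2\theta_1\theta .
\]
Thus $\nabla\Omega\in\C\theta$ forces $b=0$, that is, $r=1$ and $k=0$. By \eqref{crit}, we conclude that $B_1\subset\cC(u)$, and that $k+i\bn$ is regular for $k\ne0$.

\emph{Step 2.} At $i\bn$ we have $\Omega=0$ and $\partial_2\Omega\ne0$. Every nearby leaf with $\omega\ne0$ contains a point $i\bn+\eta\bn'$ with real $\eta\ne0$, which is regular. So $W$ is holomorphic near $i\bn$ off the hypersurface $\Omega=0$. We claim that $\Omega W(0)$ is almost surely holomorphic across it.

Fix $(\zeta_1,\zeta_3)$ near $(i/2,0)$ and an integer $n\ge0$. Let $A(t)$ be the residue in $\zeta_2$ of $\zeta_2^nW(t,\zeta)$ at the zero of $\Omega$. By \eqref{ode}, $W(t)-e^{it\Omega}W(0)$ is holomorphic. Hence
\[
A(t)=\frac1{2\pi i}\oint\zeta_2^ne^{it\Omega}W(0,\zeta)d\zeta_2 .
\]
The contour may be arbitrarily small, so $A$ is entire of exponential type zero. If $A$ is not constant, then it has a zero by Hadamard's theorem, and it has $o(T)$ zeros in $|t|\le T$ by Jensen's formula.

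The function $A$ depends measurably on $U$. Thanks to the normalization in $x_\perp$, replacing $U$ by $\Theta_sU$ only translates $u$ in $t$ and $x_1$. So it replaces $A$ by a nonzero multiple of $A(\cdot+s)$. (We measure time before the scaling, which depends only on the invariant $V$.) Consider the event that $A\not\equiv0$ has a zero in $|t|<R$. For almost every $U$ in this event, the orbit returns to it at integer times with positive frequency. This would give at least $cT$ zeros in $|t|\le T$. The event is therefore null, and $A$ is almost surely constant.

Thus $A'(0)=0$ for all $n$ and for a countable dense set of $(\zeta_1,\zeta_3)$, hence for all $(\zeta_1,\zeta_3)$. This says that the principal part of $\Omega W(0)$ vanishes, as claimed.

\emph{Step 3.} The function \eqref{W} for $w=u(\cdot+h)-u$ is $W(t+h)-W(t)$. It equals $(e^{ih\Omega}-1)e^{it\Omega}W(0)$ up to a holomorphic term. So it is holomorphic near $i\bn$, and it is tempered there by Cauchy's formula. By \eqref{crit}, $\bn\in\cC(w)$.

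Suppose now that $[0,\Lambda\bn)\subset\cC(w)$ with $\Lambda>1$, and let $\Omega$ be real at a point of $\R^3+i\Lambda\bn$. By \eqref{imag}, $3\alpha^2+\zeta_3^2=\Lambda^2-1>0$. Shrink $(\alpha,\zeta_3)$, and decrease $\Im\xi$ so as to keep this relation. Since \eqref{oblique} has positive derivative in real $\eta$, we can adjust $\eta$ to keep $\Omega$ fixed. So the leaf enters $\R^3+i\cC(w)$, and $\Lambda\bn\in\cC(w)$ by \eqref{crit}. Hence $\cC(w)$ contains the rays through all vertices of $\cK$, and convexity concludes the proof.
\end{proof}

\begin{lemma}\label{growth}
For $w$ as in Lemma \ref{entire}, the quantity
\[
H(\lambda)=\sup_{t\in\R}\sup_{\theta\in\lambda\cK}e^{-\lambda|t|}\|e^{\theta\cdot x}w(t)\|_{L^2}
\]
is at most $e^{C\lambda\log\lambda}$ for large $\lambda$.
\end{lemma}
\begin{proof}
Put $d=\delta/10$ and $\Lambda=\lambda+d$. It suffices to show $H(\Lambda)\le\Lambda^CH(\lambda)$. By convexity, we need only consider $\theta=\Lambda\bn$. By \eqref{lin}, $\|e^{\theta'\cdot x}g\|_{L^1\cap L^2}\le CH(\lambda)e^{\Lambda|t|}$ for $\theta'\in\lambda\cK+B_{3\delta/2}$. So Lemma \ref{high} treats $|k|\ge\Lambda^4$. It remains to prove
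\begin{equation}\label{pt}
|\hat w(t,\zeta)|\le\Lambda^CH(\lambda)e^{\Lambda|t|}
\end{equation}
at $\zeta^0=k+i\Lambda\bn=\xi_0\bn+\eta_0\bn'+k_3e_3$ with $|k|\le\Lambda^4$.

If $|\Im\Omega(\zeta^0)|\ge2\Lambda$, this follows from \eqref{W}. Otherwise \eqref{imag} shows that $\xi_0$ and $k_3$ are $O(\Lambda)$, and that $D=3\xi_0^2+1+k_3^2$ has real part $-2\Lambda^2+O(1)$. On the rectangle $|\Re z|\le\Lambda^4$, $|\Im z|\le d$, define
\begin{gather*}
s=1-\Lambda^{-9}z^2,\qquad\eta=\eta_0+z,\qquad\zeta_3=sk_3,\\
\xi=s\xi_0+\frac{\Lambda^{9/5}}D\Bigl(\arctan\frac\eta{\Lambda^{3/5}}-\arctan\frac{\eta_0}{\Lambda^{3/5}}\Bigr).
\end{gather*}
This analytic disc passes through $\zeta^0$, and the second term of $\xi$ is $O(\Lambda^{-1/5})$. We have
\[
\Im\zeta=(\Lambda-\Lambda^{-8}(\Re z)^2)\bn+(\Im z)\bn'+o(1)\in\lambda\cK+B_{3d}.
\]
On the vertical sides, $\Im\zeta+B_d\subset\lambda\cK$, so \eqref{pt} holds by the definition of $H$. On the sides $\Im z=\pm d$, we insert the formulas into \eqref{oblique} and use $\Im s=O(\Lambda^{-5})$. With $y=\Re\eta$, we get
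\[
\pm2\Im\Omega\ge3dy^2+\frac d2\,\frac{\Lambda^{12/5}}{\Lambda^{6/5}+y^2}-C\Lambda\ge\frac d4\Lambda^{6/5}-C\Lambda\ge4\Lambda .
\]
So \eqref{pt} holds there by \eqref{W}. The maximum principle gives it at $\zeta^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $w$ be as above. Put $\psi=\exp(\lambda^{3/2}(1-\sqrt{1+t^2}))$ and $Z=\psi e^{\lambda x_1}w$, and let $\|\cdot\|$ be the norm of $L^2(\R^4)$. We take the Fourier transform of the equation
\[
(\partial_t+\partial_1(\Delta-1))(\psi w)=\psi'w-\partial_1(\psi g)
\]
at the frequency $(\omega,\xi,k_\perp)$, where $\xi=k_1+i\lambda$. Up to a factor $-i$, the symbol is $\xi^3+(1+|k_\perp|^2)\xi-\omega$. It has a real root $\xi_0$ and two roots $\xi_\pm=-\xi_0/2\pm i(1+|k_\perp|^2+3\xi_0^2/4)^{1/2}$. We have
\[
|\xi-\xi_0|\ge\lambda,\qquad|\xi-\xi_-|\ge\max(\lambda,|\xi|/3),\qquad|\xi-\xi_+|\ge|k_1+\xi_0/2| .
\]
Apply the inequality $\sup|y|^2\le2\|y\|_{L^2}\|y'+i\xi_0y/2\|_{L^2}$ in $x_1$, and integrate in $(\omega,k_\perp)$. This gives
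\[
\sup_{x_1}\norm{Z}_{L^2_{t,x_\perp}}^2\le2\|Z\|\bigl(3\lambda^{-1}\|\psi e^{\lambda x_1}g\|+\lambda^{-1/2}\|Z\|\bigr).
\]
Let $\tau=\exp(-\lambda^{5/4}/2)$. By Lemma \ref{growth}, the region $|t|\ge1$ contributes at most $\tau$ to $\|\psi e^{\lambda x_1}g\|$, and the region $|x_1|\ge\lambda^{1/4}$ contributes at most $\tau$ to $\|Z\|$. For $|t|\le1$, we have $|g|\le C|w|$. Therefore
\[
\|Z\|^2\le C\lambda^{-1/4}\|Z\|(\|Z\|+\tau)+\tau^2,
\]
and so $\|Z\|\le2\tau$ for large $\lambda$.

If $w(0)\ne0$, the times $|t|\le\lambda^{-3/4}$ alone give $\|Z\|\ge e^{-C\lambda}$, which is a contradiction. Hence $u(h)=u(0)$ for all $h$. It follows that $u=(1-\Delta)^{-1}|u|^p>0$. Positive decaying solutions of this equation are radial about some point \cite{GNN} and unique \cite{Kw}. So $u$ is a translate of $Q$.
\end{proof}

\section{Large scale limits}
From now on, we assume \eqref{K} and fix an admissible solution $u$. Let $L_n\to\infty$. For a density $a$ and $\varphi(s,\sigma)\in C_c^\infty((0,\infty)^2)$, set
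\[
\langle a,\varphi\rangle_n=\frac1{L_n}\iint a(t,x)\varphi(t/L_n,x_1/t)\,dx\,dt .
\]
By \eqref{hess}, we may pass to a subsequence along which this converges for every density used below. The limit is a Radon measure, denoted by $[a]$. We call $z$ an \emph{$(R,\eta)$-center} at time $t$, for a given speed $c$, if $\|u(t,z+\cdot)-Q_c\|_{L^2(B_{10R})}<\eta$.

\begin{proposition}\label{limit}
\begin{enumerate}
\item For $0<\eta\le c$, we have $[g_c]\le0$ and
\begin{equation}\label{diss}
\bigl|[j-cu^2]\bigr|+\bigl|[e+\kappa cu^2]\bigr|\le2\eta[u^2]-C\eta^{-1}[g_c].
\end{equation}
The same holds on $\{\sigma>\eta\}$ with the constant $c$ replaced by the variable $\sigma$.
\item Suppose $\varphi\ge0$ and $[g_c](\varphi)=0$. Let $\mathcal E$ be the set of $(t,x)$ such that no $(R,\eta)$-center at time $t$ lies within distance $R$ of $x$. Then $\limsup_n\langle\mathbf 1_{\mathcal E}u^2,\varphi\rangle_n\le C\int_{|x|>R-2}Q_c^2$, where $C$ is independent of $R$ and $\eta$.
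\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\varphi\ge0$, and extend $u$ by $u(0)$ for $t<0$. Define measures on $\cX$ by
\[
\nu_n=\frac1{L_n}\iint\varphi(t/L_n,x_1/t)\,\delta_{u(t+\cdot,x+\cdot)}\,dx\,dt .
\]
Let $\tilde a(U)$ be the integral of the density $a$ of $U$ against a fixed nonnegative bump function on $\R^4$ of integral one. Then $\int\tilde a\,d\nu_n=\langle a,\varphi\rangle_n+o(1)$. Taking $a=u^2$ and translating the bump, we see that $\nu_n$ is bounded on compact subsets of $\cX\setminus\{0\}$. Let $\nu$ be a vague limit there. It is carried by solutions, and it is invariant under space-time translations because $L_n\to\infty$.

Consider the defect $\mathfrak d(a)=[a](\varphi)-\int\tilde a\,d\nu$. By lower semicontinuity, $\mathfrak d(a)\ge0$ if $a$ is a sum of squares of linear expressions in $u,\nabla u,\nabla^2u$. Integration by parts gives $\mathfrak d(\partial_1^2u\,\Delta u)=\mathfrak d(|\nabla\partial_1u|^2)$.

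The defect vanishes for $F(u)$, $f(u)^2$ and $f(u)\nabla^2u$. Indeed, a small neighborhood of $0\in\cX$ contributes uniformly little, by \eqref{cube} and the Cauchy--Schwarz inequality. For the first two densities, $\tilde a$ is continuous on $\cX$. For the third, it becomes continuous when we mollify $f(u)$ in $x$, and the resulting error is uniformly small since $f(u)$ is bounded in $H^{1/2}$.

We identify the nonzero solutions with $\cY\times\R^3$ by means of $z_U(0)$. Invariance in space gives $\nu=\PP\otimes dx$, and invariance in time shows that $\PP$ is $\Theta$-invariant. Moreover, $\int\tilde a\,d\nu=\int\bar a\,d\PP$. In particular, \eqref{integrable} holds. By Lemma \ref{velocity},
\begin{equation}\label{split}
\begin{aligned}
-[g_c](\varphi)={}&\int(\bar e+\kappa cM)(c-V_1)\,d\PP\\
&+\mathfrak d\bigl((\Delta u)^2+2|\nabla\partial_1u|^2+c(1+\kappa)|\nabla u|^2+2\kappa c(\partial_1u)^2+\kappa c^2u^2\bigr).
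\end{aligned}
\end{equation}
By \eqref{K}, we have $\bar eV_1=\bar q<0$ almost surely. This leaves two cases.
\begin{itemize}
\item If $V_1>0$, then $U$ is a soliton by Theorem \ref{rigid}. By \eqref{kappa}, the integrand in \eqref{split} equals $\kappa M(c-V_1)^2$.
\item If $V_1<0$, then $\bar e>0$. The integrand is at least $\kappa cM(c-V_1)$, and also at least $c(\bar e+\kappa cM)$.
\end{itemize}
In both cases, $M|V_1-c|+|\bar e+\kappa cM|$ is at most $2\eta M$ plus $C/\eta$ times the integrand. The defects of $j-cu^2$ and $e+\kappa cu^2$ are at most $C/c$ times the last term of \eqref{split} in absolute value. This proves \eqref{diss}. The statement for variable $\sigma$ follows by taking densities with respect to a common measure and using rational $c$.

If $[g_c](\varphi)=0$, then $\mathfrak d(u^2)=0$ and $\PP$ is concentrated on the soliton of speed $c$. The set of $U\in\cX$ having an $(R,\eta)$-center in $B_{R-1}$ at time $0$ is open. On this set, apply lower semicontinuity to the integral of $U(0)^2$ against a normalized bump function supported in $B_1$. This gives
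\[
\liminf_n\langle\mathbf 1_{\mathcal E^c}u^2,\varphi\rangle_n\ge\PP(\cY)\int_{B_{R-2}}Q_c^2 .
\]
Since $[u^2](\varphi)=\PP(\cY)M[Q_c]$, (2) follows.
\end{proof}

By \eqref{dJ}, \eqref{dN} and Helly's theorem, we may also assume that
\[
\cJ_\rho(L_ns)\to\cJ^\infty_\rho(s),\qquad\cN_\beta(L_ns)\to\cN_\beta^\infty(s)
\]
for all $s>0$, $\rho$ and $\beta$. The second convergence is locally uniform. For $\rho\ge0$, the function $\cJ^\infty_\rho$ is nonincreasing, and its derivative is the $s$-marginal of $\rho[g_\sigma]/s$.

A distribution $J$ on $(0,\infty)$ is called an \emph{equilibrium} if, for some such sequence $L_n$, we have $\cJ_\rho^\infty(s)=\int\rho J$ for all $s$ and $\rho$. In that case $[g_\sigma]=0$, and \eqref{diss} gives
\begin{equation}\label{equil}
[j]=\sigma[u^2],\qquad[e]=-\kappa\sigma[u^2].
\end{equation}
By \eqref{second}, $\kappa\cN^\infty_\beta(s)=-\int\beta''J$. So every equilibrium is a concave function. Clearly $|J(\sigma)|\le C(1+\sigma)$.

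For an arbitrary sequence $L_n$, \emph{the limits of $\cJ^\infty(s)$ as $s\to0$ and as $s\to\infty$ are equilibria}. To see this, replace $L_n$ by $s_nL_n$, where $s_n\to0$ or $s_n\to\infty$ sufficiently slowly.

\section{Proof of Theorem \ref{main1}}
The monotonicity just obtained has an error $o(1)$ on each dyadic time interval, and these errors could accumulate. The main step excludes this by looking at an almost minimal equilibrium.

\begin{lemma}\label{unique}
There is exactly one equilibrium $J$, and $\cJ_\rho(t)\to\int\rho J$ as $t\to\infty$ for all $\rho$.
\end{lemma}
\begin{proof}
Fix $\sigma_0>0$ and a large number $A$. Let $m_0$ be given by Lemma \ref{small} with $b=\sigma_0/2$. Let $\ell$ be the infimum of $J(\sigma)+A(\sigma-\sigma_0)^2$ over all equilibria $J$ and all $\sigma>0$. Every equilibrium lies above the parabola $P(\sigma)=\ell-A(\sigma-\sigma_0)^2$. By concavity, $D=J-P\ge0$ satisfies
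\begin{equation}\label{semi}
D(\sigma+y)\le2D(\sigma)+2Ay^2\qquad(|y|<\sigma).
\end{equation}

Let $h>0$ be so small that $Ah\ll1$. Choose an equilibrium $J$, with sequence $L_n$, and a point $\sigma_*$ such that $D(\sigma_*)\le h^2$. Then $|\sigma_*-\sigma_0|\le CA^{-1/2}$. Put $I_r=(\sigma_*-rh,\sigma_*+rh)$. Take a cutoff $0\le\beta\le1$ which equals one on $I_2$, is supported in $I_3$, and satisfies $|\beta^{(i)}|\le Ch^{-i}$. By \eqref{semi},
\[
\kappa\lim_n\cN_\beta(L_ns)=-\int\beta''J\le CAh
\]
locally uniformly in $s$.

We claim that, if $h$ is small enough, $\cN_\beta(t)<m_0$ for all large $t$. Otherwise, let $t_n$ be the first time after $L_n$ at which $\cN_\beta=m_0$. Then $t_n/L_n\to\infty$. Consider a large scale limit along $t_n$, and let $J_0$ be the equilibrium obtained from it as $s\to0$. Lemma \ref{small} applies on $[L_n,t_n]$ with $I=I_2$. It gives $J_0\le J$ on $I_2$. By \eqref{semi}, $J_0-P\le CAh^2$ on $I_4$. Since the limit as $s\to\infty$ is also an equilibrium,
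\[
\int\rho P\le\cJ_\rho^\infty(s)\le\int\rho\,(P+CAh^2)\quad\text{for all }s>0\text{ and }0\le\rho\in C_c^\infty(I_4).
\]
It follows that $|\cJ^\infty_{\beta''}|\le CAh$, and that $-[g_\sigma]$ has mass at most $CAh^3$ on $(\frac12,1)\times I_3$. Now \eqref{diss} with $\eta=(Ah^3)^{1/2}$ yields
\[
\int_{1/2<s<1}|\beta'|\,d\bigl(|[j-\sigma u^2]|+|[e+\kappa\sigma u^2]|\bigr)\le C(Ah)^{1/2}.
\]
By \eqref{second}, the mean of $\cN^\infty_\beta$ on $[\frac12,1]$ is at most $C(Ah)^{1/2}$. By \eqref{dN}, so is its oscillation. For small $h$ this contradicts $\cN_\beta^\infty(1)=m_0$, and the claim is proven.

By the claim and Lemma \ref{small}, $\cJ_\rho(t)$ converges as $t\to\infty$ whenever $0\le\rho\in C_c^\infty(I_2)$. So all equilibria agree on $I_2$. Since $\sigma_0$ and $A$ are arbitrary, they agree on a dense set, and hence everywhere by continuity. In any large scale limit, the monotone function $\cJ_\rho^\infty$ thus has the same limit at $0$ and at $\infty$. This proves the lemma.
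\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{unique}, every large scale limit satisfies $[g_\sigma]=0$ and \eqref{equil}. Moreover, $\cN_\beta(t)\to\int\beta\,d\mu$, where $\mu=-J''/\kappa$. This measure has mass at most $M[u_0]$ and bounded support, by Lemma \ref{small} (2). The functional $\cJ_{\beta'}$ differs from $\int\beta(\sigma)e\,dx$ by a weighted mass, which converges. So the latter integral converges too, and \eqref{equil} identifies the limit:
\begin{equation}\label{elimit}
\int\beta(\sigma)e\,dx\to-\kappa\int\sigma\beta\,d\mu .
\end{equation}

Fix $b>0$. Suppose that $c>b$ and $\mu(\{c\})<m_0$. Then Lemma \ref{small} gives $[j]\le\frac\sigma2[u^2]$ near $\sigma=c$, and so $\mu$ vanishes near $c$ by \eqref{equil}. Thus $\mu$ consists of finitely many atoms in $(b,\infty)$. When $x_1/t$ ranges over a closed subset of $[b,\infty)$ without atoms, $u(t)$ tends to zero in $L^2$. By \eqref{elimit} and Lemma \ref{small} (2), it also tends to zero there in $H^1$.

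Let $c$ be an atom with mass $m$. Take a cutoff $\beta$ which equals one near $c$ and whose support contains no other atom, and put $w(t)=\beta(\sigma)u(t)$. Then
\begin{equation}\label{ME}
M[w(t)]\to m,\qquad E[w(t)]\to-\kappa cm .
\end{equation}
On $\supp\beta$, the measures $[u^2]$, $[j]$ and $[e]$ are carried by $\sigma=c$. So $[g_c]=[g_\sigma]=0$ there, and Proposition \ref{limit} (2) applies to every large scale limit.

At time $t$, consider the $(R,\eta)$-centers within distance $R$ of $\{\sigma\in\supp\beta\}$. Choose a maximal $4R$-separated family $z_1,\dots,z_{n(t)}$ among them. Below, $o(1)$ refers to the limit $t\to\infty$ followed by $R\to\infty$ and $\eta\to0$. The points $z_i$ satisfy $e_1\cdot z_i/t\to c$. The balls $z_i+B_{2R}$ are disjoint, so
\[
n(t)M[Q_c]\le m+o(1).
\]
On the other hand, the balls $z_i+B_{5R}$ cover the complement of $\mathcal E$ in $\{\sigma\in\supp\beta\}$. By Proposition \ref{limit} (2), the average of $n(\cdot)M[Q_c]$ over $[t,2t]$ is therefore at least $m-o(1)$. Hence $m=nM[Q_c]$ for an integer $n$, and $n(\cdot)=n$ outside a fraction $o(1)$ of $[t,2t]$. At the times when $n(\cdot)=n$, the balls $z_i+B_{2R}$ contain all the mass of $w$ up to $o(1)$.

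Letting $R\to\infty$ and $\eta\to0$ slowly with $t$, we obtain a set of density one along which $|z_i-z_k|\to\infty$ for $i\ne k$ and
\[
r(t):=w(t)-\sum_{i=1}^nQ_c(\cdot-z_i(t))\to0\quad\text{in }L^2 .
\]
Since $r$ is bounded in $H^1$, we have $E[w]=nE[Q_c]+\|\nabla r\|_{L^2}^2+o(1)$. By \eqref{kappa} and \eqref{ME}, $r\to0$ in $H^1$.

We list the atoms in decreasing order, each repeated $n$ times. This defines the sequence $c_j$ and proves (1). By a diagonal argument, there is a set $\mathcal T$ of density one which is eventually contained in each of the countably many sets obtained above. This gives (2).

Finally, suppose $n=1$. Then \eqref{ME} says that $M[w(t)]\to M[Q_c]$ and $E[w(t)]\to E[Q_c]$ as $t\to\infty$, with no restriction on $t$. Recall that minimizing sequences for $\int|\nabla w|^2-\frac2{p+1}|w|^{p+1}$ at mass $M[Q_c]$ converge in $H^1$ to $\pm Q_c$, up to translations and subsequences \cite{CL,Kw}. This functional is at most $E[w]$, and $E[-Q_c]>E[Q_c]$. Hence $\inf_z\|w(t)-Q_c(\cdot-z)\|_{H^1}\to0$, which proves (3).
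\end{proof}

\end{document}
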